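\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[headings]{fullpage}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{theorem*}{Theorem ($\GL(2)$ newforms)}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\p}{\mathfrak p}
\newcommand{\OF}{{\mathfrak o}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\GSp}{{\rm GSp}}
\newcommand{\GSpin}{{\rm GSpin}}
\newcommand{\K}[1]{{\rm K}(\p^{#1})}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\ind}{{\rm ind}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\vl}{{\rm vol}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\simi}{{\rm sim}}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\FF}{\mathcal F}
\newcommand{\ep}{\epsilon}

\begin{document}

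\title{Paramodular newforms with nebentypus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be an irreducible, admissible representation of $\GSpin(2n+1)$ over a $p$-adic field, and suppose that its central character is ramified. We introduce compact open subgroups of paramodular type, each carrying a character, and determine their eigenvectors in $\pi$ at every level. Every generic $\pi$ has a unique newform. Its level is the conductor of $\pi$, its Hecke eigenvalues give $L(s,\pi)$, and it freely generates the oldforms. We also classify the non-generic $\pi$ that have such vectors, determine their newforms and oldforms, and construct a twisting operator whose values are newforms.
\end{abstract}
\maketitle

\section{Introduction}
Suppose that $f$ is an elliptic newform with nebentypus $\omega$ and that $\chi$ is a Dirichlet character. The twist of $f$ by $\chi$ has nebentypus $\chi^2\omega$, and it belongs to a unique newform; see \cite{AL}. A theory of newforms that is closed under twisting must therefore allow ramified central characters.

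For $\GL(2)$ the local form of such a theory is due to Casselman \cite{Ca}. Let $F$ be a $p$-adic field, with ring of integers $\OF$, maximal ideal $\p=\varpi\OF$ and residue field of order $q$. Let $\omega$ be a character of $F^\times$ of conductor $c>0$. Given a representation $(\pi,V)$ of $\GL(2,F)$ with central character $\omega$ and an integer $m\ge c$, write $V(m)$ for the space of $v$ with $\pi(k)v=\omega(k_{22})v$ for all $k\in\Gamma_0(\p^m)$.

\begin{theorem*}
Let $(\pi,V)$ be a generic, irreducible, admissible representation of $\GL(2,F)$ with central character $\omega$ and conductor $a(\pi)$. Then $V(m)=0$ for $m<a(\pi)$, and $\dim V(m)=m-a(\pi)+1$ for $m\ge a(\pi)$. A suitably normalized vector in $V(a(\pi))$ has zeta integral $L(s,\pi)$.
\end{theorem*}

In this paper we prove the corresponding theorem for the split groups $G=\GSpin(2n+1,F)$ of every rank $n\ge1$, and for all their irreducible representations with ramified central character. This is the family that begins with $\GL(2)$ and $\GSp(4)$. Its dual groups are the groups $\GSp(2n,\C)$.

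The roots of $G$ are $\pm\ep_i$ and $\pm\ep_i\pm\ep_j$, and $G$ has a Levi subgroup $M=F^\times\times\GL(n,F)$ whose first factor is the center. For $m\ge nc$ put $l=m-(n-1)c$, and let $\K{m}$ be generated by $M(\OF)$ and the root subgroups
$$
x_{\ep_i}(\OF),\qquad x_{\ep_i+\ep_j}(\p^{-l}),\qquad x_{-\ep_i}(\p^{l}),\qquad x_{-\ep_i-\ep_j}(\p^{l+c}).
$$
For $n=1$ this is $\Gamma_0(\p^m)$. For $n=2$ it consists of the elements of unit similitude in
$$
\begin{bmatrix}
\OF&\OF&\OF&\p^{-l}\\ \p^l&\OF&\OF&\OF\\ \p^l&\OF&\OF&\OF\\ \p^m&\p^l&\p^l&\OF
\end{bmatrix}.
$$
Let $d(g)$ be the lower right entry of $g$ in the spin representation. Then $\omega\circ d$ is a character of $\K{m}$. For a smooth representation $(\pi,V)$ of $G$ with central character $\omega$ we set
$$
V(m)=\{v\in V:\ \pi(k)v=\omega(d(k))v\text{ for }k\in\K{m}\}.
$$
We will define commuting level raising operators $\theta_0,\dots,\theta_n:V(m)\to V(m+1)$.

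Every irreducible $\pi$ with central character $\omega$ is uniquely an induced representation $\tau\rtimes\pi'$ of the following kind (Lemma \ref{rochelemma}). The representation $\tau$ of $\GL(k,F)$, $0\le k\le n$, is irreducible and its supercuspidal support consists of unramified characters. The supercuspidal support of $\pi'$ contains no unramified character and no unramified multiple of $\omega$. We write $L(s,\pi)$ and $a(\pi)$ for Shahidi's $L$-factor and conductor attached to the standard representation of $\GSp(2n,\C)$. The remaining notation is explained in section \ref{notationsec}, and the proof occupies section \ref{gspinsec}.

\begin{maintheorem}
Let $(\pi,V)$ be an irreducible, admissible representation of $\GSpin(2n+1,F)$ whose central character has conductor $c>0$, and write $\pi=\tau\rtimes\pi'$ as above. Let $\tau^-$ be the highest derivative of $\tau$, a representation of $\GL(j,F)$, and put $r=n-j$.
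\begin{enumerate}
\item[i)] Some $V(m)$ is non-zero if and only if $\pi'$ is generic and $\tau^-$ is unramified. This holds, with $r=n$, for every generic $\pi$. For tempered $\pi$ it holds only if $\pi$ is generic.
\end{enumerate}
Assume that this condition holds.
\begin{enumerate}
\item[ii)] We have $a(\pi)\ge nc$. The space $V(m)$ is zero for $m<a(\pi)$, and $V(a(\pi))$ is spanned by a single non-zero vector $v_\pi$, the newform.
\item[iii)] For $m\ge a(\pi)$, the vectors $\theta_0^{i_0}\cdots\theta_r^{i_r}v_\pi$ with $i_0+\dots+i_r=m-a(\pi)$ are a basis of $V(m)$. Thus
$$
\dim V(m)=\binom{m-a(\pi)+r}{r}.
$$
\item[iv)] Let $\mu_i=\diag(\varpi1_i,1_{n-i})\in\GL(n,F)$, and let $\lambda_i$ be the eigenvalue on $v_\pi$ of the double coset $\K{a(\pi)}\mu_i\K{a(\pi)}$. Then
$$
L(s,\pi)^{-1}=\sum_{i=0}^n(-1)^iq^{-i(2n-i)/2}\lambda_i\,q^{-is}.
$$
\item[v)] Suppose that $\pi$ is generic, and write $L(s,\pi)=\prod_{i=1}^n(1-\alpha_iq^{-s})^{-1}$, where some $\alpha_i$ may be zero. The Whittaker function $W_\pi$ of $v_\pi$ satisfies $W_\pi(1)\ne0$. For $\nu\in\Z^n$,
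$$
W_\pi(\varpi^\nu)=
\begin{cases}
\delta_B^{1/2}(\varpi^\nu)\,s_\nu(\alpha_1,\dots,\alpha_n)\,W_\pi(1)&\text{if }\nu_1\ge\dots\ge\nu_n\ge0,\\
0&\text{otherwise.}
\end{cases}
$$
\end{enumerate}
\end{maintheorem}

Paramodular newforms for $\GSp(4)$ with trivial central character are the subject of \cite{RS}. Johnson-Leung and Roberts \cite{JR} constructed an operator that twists paramodular vectors by a quadratic character, which is the case where the central character stays trivial. In section \ref{twistsec} we twist, in any rank, by any character that makes the central character ramified. The resulting vector has exactly the level $a(\chi\otimes\pi)$.

The closest earlier work is that of Okazaki \cite{O}. He introduced the groups $\K{m}$ for $n=2$ and proved, using theta lifts, the existence and uniqueness of the newform of a generic representation of $\GSp(4,F)$. He also computed its zeta integral and obtained the statement on tempered representations. See \cite{LZ} for a use of his theorem in Iwasawa theory. Okazaki moreover expresses the root number through the newform, and we do not generalize that formula. For $n\ge3$ we know of no previous result with ramified central character. The case of trivial central character is the setting of a conjecture of Gross \cite{G}, studied in \cite{T}, \cite{Ch1} and \cite{Ch2}. We neither use nor treat that case. Its groups and its predicted dimension formula differ from ours.

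The proof has three steps. First, we identify $V(m)$ with the intersection of two subspaces, lying in two opposite Jacquet modules for the subgroup $\GSpin(2n)$. Each Jacquet module is a representation of the mirabolic subgroup of $\GL(n+1)$, as in the $P_3$-theory of \cite{RS}. The even orthogonal subgroup already plays a central role in \cite{T}, and our Lemma \ref{coverlemma} is an instance of the theory of covers \cite{BK}, \cite{Ro1}, which we prove directly so as to include $p=2$. Second, we compare these Jacquet modules with a representation of $\GL(n+1,F)$ and apply \cite{JPSS}. Highest derivatives enter here, as they do for general linear groups in \cite{AKY}. Third, we find the minimal level by computing a Plancherel measure as a product of volumes, an idea that goes back to \cite{BHK}.

The inequality $a(\pi)\ge nc$ cannot be improved: equality holds for $\pi=\tau\rtimes\omega$ with $\tau$ an unramified representation of $\GL(n,F)$. If $\tau$ is generic then $r=n$, and if $\tau$ is one-dimensional then $r=1$.

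\section{Notation and preliminaries}
\label{notationsec}
Throughout, $F$ is a finite extension of ${\mathbb Q}_p$, with no condition on $p$. The additive character $\psi$ has conductor $\OF$, and $\OF$ has volume one. The character $\omega$ has conductor $c>0$, and $1+\p^0$ means $\OF^\times$. Representations are smooth and complex. Parabolic induction is normalized, and other inductions are not. We write $K_n=\GL(n,\OF)$ and $\varpi^\nu=\diag(\varpi^{\nu_1},\dots,\varpi^{\nu_n})$, and $s_\nu$ is the Schur function.

Let $\Lambda$ be the exterior algebra of $F^n$, with its usual basis $e_I$, $I\subset\{1,\dots,n\}$. Let $E_i$ be exterior multiplication by $e_i$, and let $D$ act on $\Lambda^j$ by $(-1)^j$. Transposes refer to the basis $e_I$. For $t\in F$ and $i<j$ put
$$
x_{\ep_i}(t)=1+tE_iD,\quad x_{\ep_i+\ep_j}(t)=1+tE_iE_j,\quad x_{\ep_i-\ep_j}(t)=1+tE_i\,{}^tE_j,\quad x_{-\alpha}(t)={}^tx_\alpha(t).
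$$
The group $M=F^\times\times\GL(n,F)$ acts on $\Lambda$, the first factor by scalars and the second in the natural way. The group generated by $M$ and the $x_\alpha(t)$ is $G=G_n=\GSpin(2n+1,F)$ in its spin representation. We put $G_0=F^\times$. The similitude character $\simi$ sends $(z,g)\in M$ to $z^2\det g$. The involution $\iota(g)={}^tg^{-1}$ preserves $G$. For a representation $V$ of $G$ or of a general linear group, $V^\iota$ is its composition with $\iota$.

A bar over a subgroup denotes its transpose. Let $B=TU$ be the Borel subgroup given by the positive roots, with modulus $\delta_B$. Whittaker functionals refer to the character $\psi_U$ of $U$ that equals $\psi$ on each simple root group. Let $P_k$ be the standard parabolic subgroup with Levi factor $L_k=\GL(k,F)\times G_{n-k}$, let $N_k$ be its unipotent radical, and let $Q_k=\bar P_k$. We write $\tau\rtimes\pi'=\Ind_{P_k}^G(\tau\otimes\pi')$, and abbreviate $P=P_n$ and $N=N_n$. Let $Z\subset N$ be generated by the $x_{\ep_i+\ep_j}(t)$. The centralizer of $D$ in $G$ is $H=\GSpin(2n,F)$, and $MZ$, $M\bar Z$ are opposite parabolic subgroups of $H$. We identify
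$$
\GL(n,F)N/Z=\GL(n,F)\ltimes F^n
$$
with the mirabolic subgroup $\PP=\PP_{n+1}$ of $\GL(n+1,F)$.

Let $d(g)$ be the coefficient of $e_\emptyset$ in $ge_\emptyset$. By the Bruhat decomposition, $d(g)\ne0$ exactly when $g\in NM\bar N$. If $\alpha$ is a root in $N$ and $u=1+ty\neq0$, a computation in $\SL(2)$ gives
\begin{equation}
\label{sl2eq}
x_\alpha(t)x_{-\alpha}(y)=x_{-\alpha}(y/u)\,\alpha^\vee(u)\,x_\alpha(t/u),\qquad d(\alpha^\vee(u))=u^{-1}.
\end{equation}

We need slightly more groups than appear in the introduction. For integers $l\ge c$ and $l-c\le b\le l$, let $K(l,b)$ be generated by $M(\OF)=\OF^\times\times K_n$ and
\begin{equation}
\label{geneq}
x_{\ep_i}(\OF),\qquad x_{\ep_i+\ep_j}(\p^{-b}),\qquad x_{-\ep_i}(\p^{l}),\qquad x_{-\ep_i-\ep_j}(\p^{b+c}).
\end{equation}
Thus $\K{m}=K(l,l)$ with $l=m-(n-1)c$.

\begin{lemma}
\label{grouplemma}
The group $K=K(l,b)$ is compact and open, and
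$$
K=(K\cap N)M(\OF)(K\cap\bar N)=(K\cap\bar N)M(\OF)(K\cap N).
$$
The groups $K\cap N$ and $K\cap\bar N$ are the products of the subgroups \eqref{geneq} that they contain. The function $\omega\circ d$ is a character of $K$.
\end{lemma}
\begin{proof}
A lattice $\bigoplus_j\p^{c_j}\Lambda^j(\OF^n)$ is preserved by $K$ if $0\le c_j-c_{j+1}\le l$ and $b\le c_j-c_{j+2}\le b+c$ for all $j$. We use three such lattices. For $\Lambda_1$ take $c_j=-b\lfloor j/2\rfloor$. For $\Lambda_2$ take the same values, except that $c_0=c$. For $\Lambda_3$ take $c_{2i}=-i(b+c)$ and $c_{2i+1}=-l-i(b+c)$. Their common stabilizer $K^*$ in $G$ is compact and open. It acts on $\Lambda_1/\Lambda_2=\OF/\p^c$ by $d$. Hence $d(K^*)\subset\OF^\times$, and $\omega\circ d$ is a character of $K^*$.

Let $k\in K^*$. We can write $k=ug\bar u$ with $u\in N$, $g\in M$ and $\bar u\in\bar N$. If $u=\prod x_{\ep_i}(t_i)\prod x_{\ep_i+\ep_j}(t_{ij})$, then
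$$
d(k)^{-1}ke_\emptyset=ue_\emptyset=e_\emptyset+\sum t_ie_i+\sum(t_{ij}\pm t_it_j)e_i\wedge e_j+\cdots
$$
lies in $\Lambda_1$. So $t_i\in\OF$ and $t_{ij}\in\p^{-b}$. Now $g\bar u$ preserves $\Lambda_1$ and is triangular with respect to the degree, so $g\in M(\OF)$. Therefore $\bar u$ preserves $\Lambda_3$. Looking at the coefficient of $e_\emptyset$ in $\bar u\Lambda_3$, and using $2l\ge b+c$, we find in the same way that the coordinates of $\bar u$ lie in $\p^l$ and $\p^{b+c}$. This proves $K=K^*$ and the first factorization. The second follows by taking inverses.
\end{proof}

For $b\in\Z$ put
$$
Z_b=\prod x_{\ep_i+\ep_j}(\p^{-b}),\qquad Z'_b=\prod x_{-\ep_i-\ep_j}(\p^{b+c}),\qquad J_b=Z_bM(\OF)Z'_b.
$$
For $b\ge0$ we have $J_b=H\cap K(b+c,b)$. The element $\eta=\varpi^{-1}1_n$ of $\GL(n,F)$ conjugates $J_b$ to $J_{b+2}$. Hence every $J_b$ is a group on which $\omega\circ d$ is a character. If $C$ is a compact subgroup on which $\omega\circ d$ is a character, $\pr_C$ denotes the projection onto the eigenspace of this character. For $C\subset N$ or $C\subset\bar N$ it is the average over $C$.

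\begin{lemma}
\label{intersectlemma}
Let $K=K(l,l)$, and let $K'$ be the corresponding subgroup of $G_{n-k}$, with $K'=\OF^\times$ if $k=n$. Then $Q_kK=Q_k(K\cap P)$ and $N\cap N_k\cap Q_kK\subset K$. The image of $K\cap Q_k$ in $L_k$ is $K_k\times K'$, and the character $\omega\circ d$ of $K\cap Q_k$ is pulled back from $K'$. The same holds with $Q_k,P,N,N_k$ replaced by their transposes.
\end{lemma}
\begin{proof}
We have $\bar N\subset Q_k$ and $Q_k\cap P=(Q_k\cap M)N'$, where $N'=N\cap G_{n-k}$. With Lemma \ref{grouplemma} this gives everything but the inclusion. Suppose that $u\in N\cap N_k$ lies in $(Q_k\cap P)(K\cap P)$. The components in $M$ of the two factors are inverse to each other, so $u=u'u''$ with $u'\in N'$ and $u''\in K\cap N$. The projection $N\to N'$ with kernel $N\cap N_k$ kills $u$ and maps $K\cap N$ into $K$. Hence $u'\in K$. The transposed case is identical.
\end{proof}

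A representation of $\GL(k,F)$ of finite length has \emph{unramified support} if the supercuspidal supports of its irreducible subquotients consist of unramified characters. An irreducible representation of $G_{n-k}$ with central character $\omega$ is \emph{purely ramified} if no $\GL(1)$ factor of its supercuspidal support is unramified or an unramified multiple of $\omega$. The factor $G_0$ does not count as a $\GL(1)$ factor. For example, supercuspidal representations are purely ramified.

\begin{lemma}
\label{rochelemma}
The map $(\tau,\pi')\mapsto\tau\rtimes\pi'$ is a bijection from pairs, with $\tau$ irreducible of unramified support and $\pi'$ purely ramified, to irreducible representations of $G$ with central character $\omega$. For any $\tau$ of unramified support and any purely ramified $\pi'$ we have $\tau\rtimes\pi'\cong\Ind_{Q_k}^G(\tau\otimes\pi')$.
\end{lemma}
\begin{proof}
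The Weyl group acts on a supercuspidal support $\rho_1\otimes\dots\otimes\rho_t\otimes\pi_0$ by permuting the $\rho_i$ and by replacing $\rho_i$ with $\omega\rho_i^\vee$; see \cite{AS}. We can thus arrange that $\rho_1,\dots,\rho_k$ are unramified characters, and that no other $\rho_i$ is an unramified character or an unramified multiple of $\omega$. Because $\omega$ is ramified, a Weyl group element that fixes this inertial class lies in $L_k$. Roche's theorem \cite{Ro2} says that in this situation parabolic induction from $L_k$ is an equivalence between the corresponding Bernstein components. This gives the bijection. By second adjointness \cite{Ren}, the left adjoint of $\Ind_{P_k}^G$ is the right adjoint of $\Ind_{Q_k}^G$. So the two equivalences have the same inverse, and they are isomorphic.
\end{proof}

The factors $\gamma(s,\pi,\psi)$, $L(s,\pi)$ and $\varepsilon(s,\pi,\psi)$ are those of \cite{Sh} for the Levi subgroup $\GL(1)\times G_n$ of $G_{n+1}$. For generic tempered $\pi$, the polynomial $L(s,\pi)^{-1}$ is the numerator of $\gamma(s,\pi,\psi)$. The definition extends by the Langlands classification to every $\pi$ whose tempered datum is generic: each essentially square-integrable datum $\delta$ on a general linear group contributes the factors of $\delta$ and of $\omega\delta^\vee$. The conductor is defined by $\varepsilon(s,\pi,\psi)\in\C^\times q^{-a(\pi)s}$.

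\section{Newforms for $\GL(n+1)$}
\label{glsec}
This section collects known results in the form that we need. Let $\HH=\HH_n$ be the Hecke algebra of $(\GL(n,F),K_n)$, and let $T_i$ be $q^{-i(n-i)/2}$ times the characteristic function of $K_n\mu_i^{-1}K_n$. Thus $T_0=1$ and $T_n$ acts as $\eta$. We identify $\HH$ with the symmetric Laurent polynomials in $X_1,\dots,X_n$ so that $T_i$ is the $i$th elementary symmetric polynomial. Put $\HH^+=\C[T_1,\dots,T_n]$. Let $\HH^+(i)$ be the space of polynomials of total degree at most $i$ in $T_1,\dots,T_n$. Equivalently, it is the space of symmetric polynomials of degree at most $i$ in each $X_j$. It is zero for $i<0$.

Let $E$ be a representation of $\PP$ with a Whittaker functional $\ell$. For $w\in E^{K_n}$ define the formal series
$$
\Psi(w)=\sum_{\nu_1\ge\dots\ge\nu_n}\ell(\varpi^\nu w)\,\delta_n^{-1/2}(\varpi^\nu)\,s_\nu(X_1,\dots,X_n),
$$
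where $\delta_n$ is the modulus of the Borel subgroup of $\GL(n,F)$. Shintani's formula \cite{Shi} shows that $\Psi$ is $\HH$-linear.

A \emph{standard module} of a general linear group is a product $\delta_1\times\dots\times\delta_t$ of essentially square-integrable representations with non-increasing exponents. Its $L$-factor and conductor are those of its Langlands quotient. By \cite{JS}, a standard module embeds in the space of Whittaker functions, and these functions are determined by their restrictions to the mirabolic subgroup. In particular its generic constituent is a subrepresentation. Irreducible generic representations are standard modules. Let $\Gamma_1(\p^m)$ be the group of elements of $\GL(n+1,\OF)$ whose last row is congruent to $(0,\dots,0,1)$ modulo $\p^m$.

\begin{theorem}
\label{gltheorem}
Let $\Pi$ be a standard module of $\GL(n+1,F)$ with conductor $a$ and with $L(s,\Pi)=\prod_i(1-\alpha_iq^{-s})^{-1}$. The space of $\Gamma_1(\p^a)$-fixed vectors is spanned by a vector $w$ with
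\begin{equation}
\label{essentialeq}
\Psi(w)=\prod_{i,j}(1-q^{-1/2}\alpha_iX_j)^{-1}.
\end{equation}
The $\HH$-module $\Pi^{K_n}$ is free with basis $w$, and $\Pi^{\PP(\OF)}=\HH^+w$.
\end{theorem}
\begin{proof}
Call the right side of \eqref{essentialeq} $\mathcal L$. If $\Pi$ is irreducible, then $\Psi$ maps $\Pi^{\Gamma_1(\p^m)}$ bijectively onto $\HH^+(m-a)\mathcal L$. This is the theory of the essential vector \cite{JPSS}, \cite{J}, \cite{Ma} and of its oldforms \cite{Re}.

In general, twist the factors $\delta_i$ by unramified characters and realize all the induced representations on one space of functions on $\GL(n+1,\OF)$. The conductor and the dimension of $\Pi^{\Gamma_1(\p^m)}$ are constant in this family. The Jacquet integral is holomorphic and nowhere zero, and a dense set of members is irreducible. By continuity, $\Psi(\Pi^{\Gamma_1(\p^m)})\subset\HH^+(m-a)\mathcal L$ for every member. For $\Pi$ itself $\Psi$ is injective by \cite{JS}, so equality follows by counting dimensions. Finally, $\Pi^{\PP(\OF)}$ is the union of the $\Pi^{\Gamma_1(\p^m)}$, and $\Pi^{K_n}$ is the union of the $T_n^{-i}\Pi^{\PP(\OF)}$.
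\end{proof}

For $0\le j\le n$, consider the subgroup of $\PP$ of matrices $\left[\begin{smallmatrix}g&*\\&u\end{smallmatrix}\right]$ with $g\in\GL(j,F)$ and $u$ upper triangular unipotent. A representation $\rho$ of $\GL(j,F)$, tensored with the generic character of $u$, is a representation of this subgroup. Let $\mathcal E_j(\rho)$ be its compact induction to $\PP$, and let $\hat{\mathcal E}_j(\rho)$ be its full smooth induction. By \cite{BZ}, every representation of $\PP$ has a filtration with successive quotients $\mathcal E_0(\rho_0),\dots,\mathcal E_n(\rho_n)$, the first being a subrepresentation. Here $\rho_j$ is an unramified twist of a derivative, and $\rho_0$ is the space of Whittaker coinvariants. An irreducible supercuspidal representation of $\GL(n+1,F)$ restricts to $\mathcal E_0(\C)$.

\begin{lemma}
\label{derivlemma}
i) If $\rho^{K_j}=0$, then $\hat{\mathcal E}_j(\rho)^{K_n}=0$.

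ii) Let $\Pi$ be an irreducible representation of $\GL(n+1,F)$ whose highest derivative $\Pi^-$ is a representation of $\GL(j,F)$. Then $\Pi^{K_n}\ne0$ if and only if $\Pi^-$ is unramified. In that case the annihilator of $\Pi^{K_n}$ is the kernel of a homomorphism $\HH_n\to\HH_{n-j}$ of the form
$$
\varphi(h)=h(z_1,\dots,z_j,z_0X_1,\dots,z_0X_{n-j}),\qquad z_i\in\C^\times.
$$
\end{lemma}
\begin{proof}
By the Iwasawa decomposition, a $K_n$-fixed element of $\hat{\mathcal E}_j(\rho)$ is determined by its restriction to $\GL(n-j,F)$. This restriction is a spherical Whittaker function with values in $\rho^{K_j}$, which proves i). The algebra $\HH_n$ acts on these restrictions through the constant term map $\HH_n\to\HH_j\otimes\HH_{n-j}$. Moreover $\HH_{n-j}$ acts faithfully on the spherical Whittaker functions of compact support, as one sees from $\Psi$. So if $\rho$ is irreducible and unramified, $\mathcal E_j(\rho)^{K_n}$ and $\hat{\mathcal E}_j(\rho)^{K_n}$ have the same annihilator, and it has the stated form.

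By Corollary 6.8 and Theorem 8.1 of \cite{Z}, $\Pi^-$ is irreducible, and it is the highest derivative of every non-zero $\PP$-subrepresentation of $\Pi$. Hence $\mathcal E_j(\rho)\subset\Pi\subset\hat{\mathcal E}_j(\rho)$ for an unramified twist $\rho$ of $\Pi^-$. This proves ii).
\end{proof}

\section{Newforms for $\GSpin(2n+1)$}
\label{gspinsec}
Let $(\pi,V)$ be any representation of $G$ with central character $\omega$. Its normalized Jacquet modules for $H$ are
$$
R(V)=V_Z\otimes|\det|^{-(n-1)/2},\qquad \bar R(V)=V_{\bar Z}\otimes|\det|^{(n-1)/2},
$$
with projections $p:V\to R(V)$ and $\bar p:V\to\bar R(V)$. The first is a representation of $\PP$, and the second is a representation of $\GL(n,F)\bar N/\bar Z$. We put $A(V)=R(V)^{K_n}$ and $\bar A(V)=\bar R(V)^{K_n}$. We also write $\pr_b=\pr_{J_b}$ and $V_b=\pr_bV$.

\begin{lemma}
\label{coverlemma}
i) For $b\le b'$, the maps $\pr_{b'}:V_b\to V_{b'}$ and $\pr_b:V_{b'}\to V_b$ are the averages over $Z_{b'}$ and $Z'_b$, respectively. Both of their compositions equal the scalar $[Z_{b'}:Z_b]^{-1}$.

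ii) The maps $p:V_b\to A(V)$ and $\bar p:V_b\to\bar A(V)$ are bijective.

iii) The resulting bijection $\beta_b:A(V)\to\bar A(V)$ is $\HH$-linear. Up to a positive scalar it is independent of $b$.
\end{lemma}
\begin{proof}
i) The first assertion follows from the factorizations of $J_b$ and $J_{b'}$. For the second we show that
\begin{equation}
\label{vanisheq}
\pr_b\,\pi(z)\,\pr_b=0\qquad\text{for }z\in Z\setminus Z_b.
\end{equation}
The group $K_n$ acts on $Z$ as on alternating matrices. By elementary divisors we may assume that $z=x_\alpha(t)z'$, where $\alpha=\ep_1+\ep_2$, $t\notin\p^{-b}$, and $z'$ involves only $\ep_3,\dots,\ep_n$. Choose $u\in1+\p^{c-1}$ with $\omega(u)\ne1$. Put $y=(u-1)/t\in\p^{b+c}$ and $g=\diag(u,1,\dots,1)\in K_n$. By \eqref{sl2eq},
$$
z\,x_{-\alpha}(y)=x_{-\alpha}(y/u)\,\alpha^\vee(u)\,g^{-1}zg.
$$
So the left side of \eqref{vanisheq} equals $\omega(u)^{-1}$ times itself, and it vanishes. Applying \eqref{vanisheq} to $V^\iota$, and using $\iota(J_b)=J_{-b-c}$, gives the same statement for $z\in\bar Z\setminus Z'_b$. These two facts prove i).

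ii) If $v\in V_b$ and $p(v)=0$, then the average of $v$ over $Z_{b'}$ vanishes for large $b'$. So $v=0$ by i). If $w\in A(V)$ and $p(v)=w$, then $p(\pr_{b'}v)=w$ as soon as $Z'_{b'}$ fixes $v$. Since $p(V_{b'})=p(V_b)$ by i), the map $p$ is onto. The case of $\bar p$ is symmetric.

iii) For $v\in V_b$ and $v'=\pr_{b'}v$ we have $p(v')=p(v)$ and $\bar p(v')=\bar p(\pr_bv')=[Z_{b'}:Z_b]^{-1}\bar p(v)$. This proves the independence of $b$.

An element of the Bernstein center of $H$ preserves $V_b$. It acts on $R(V)$ and on $\bar R(V)$ by one and the same element of the Bernstein center of $M$, namely its pullback along the map of supercuspidal supports \cite{BD}, \cite{Ren}. Now $A(V)$ and $\bar A(V)$ lie in the Bernstein component of $M$ attached to the character $\omega\circ d$ of $T(\OF)$. As $\omega$ is ramified, the stabilizer of this character in the Weyl group of $H$ is the Weyl group $S_n$ of $M$. So the pullback maps onto the center of this component. By the Satake isomorphism, that center induces all of $\HH$ on $K_n$-fixed vectors. Hence $\beta_b$ commutes with $\HH$.
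\end{proof}

Write $\beta=\beta_0$. For $l\in\Z$ define
$$
A_l(V)=\{w\in R(V)^{\PP(\OF)}:\ \beta w\text{ is fixed by }x_{-\ep_i}(\p^l)\text{ for all }i\}.
$$
These subspaces of $A(V)$ increase with $l$.

\begin{lemma}
\label{keylemma}
Let $K=K(l,b)$. Then $p$ maps $\pr_KV$ bijectively onto $A_l(V)$.
\end{lemma}
\begin{proof}
Since $J_b\subset K$, the map is injective by Lemma \ref{coverlemma}, and its image lies in $A_l(V)$. Conversely, let $w\in A_l(V)$ and choose $v''\in V$ with $p(v'')=w$. Take $l'\ge l$ so large that $K(l',l')\cap\bar N$ fixes $v''$, and put $v'=\pr_{K(l',l')}v''$. By Lemma \ref{grouplemma} we have $v'=\pr_{K(l',l')\cap P}v''$. Since $\PP(\OF)$ fixes $w$, it follows that $p(v')=w$.

Now put $v=\pr_Kv'$. As $K\cap P\subset K(l',l')$, the opposite factorization gives $v=\pr_{K\cap\bar N}v'$. The vector $\bar p(v')=\beta_{l'}w$ is fixed by $K\cap\bar N$, so $\bar p(v)=\bar p(v')$. Thus $\beta_bp(v)=\beta_{l'}w$, and $p(v)$ is a positive multiple of $w$.
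\end{proof}

In particular $V(m)\cong A_{m-(n-1)c}(V)$. The operator $T_i$ is a linear combination of elements $g$ for which $g^{-1}$ and $\varpi g$ are integral. Such a $g$ takes vectors fixed by $\OF^n\subset N/Z$ to vectors of the same kind. It takes vectors fixed by all $x_{-\ep_j}(\p^l)$ to vectors fixed by all $x_{-\ep_j}(\p^{l+1})$ in $\bar R(V)$. Hence $T_iA_l(V)\subset A_{l+1}(V)$. We define the level raising operators $\theta_i:V(m)\to V(m+1)$ by
\begin{equation}
\label{thetaeq}
p(\theta_iv)=T_i\,p(v),\qquad 0\le i\le n.
\end{equation}
They commute with each other. The last proof shows that $\theta_i$ is a positive multiple of the explicit operator $\pr_{\K{m+1}}\pr_{\K{m+2}}\pi(\mu_i^{-1})$.

\begin{lemma}
\label{lowerlemma}
We have $A_{c-1}(V)=0$.
\end{lemma}
\begin{proof}
Let $w\in A_{c-1}(V)$, so that $w$ and $T_nw$ lie in $A_c(V)$. Put $K=K(c,0)$ and $b=\min(c,2)$. By Lemma \ref{keylemma} there is $v\in\pr_KV$ with $p(v)=w$. Lift $T_nw$ to $\pr_{K(c,b)}V$, apply $\pi(\eta)^{-1}$, and rescale. This gives $v'\in V_{b-2}$ with $p(v')=w$ that is fixed by all $x_{-\ep_i}(\p^{c-1})$.

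Assume that $c\ge2$. Then $v,v'\in V_0$, so $v=v'$. This vector is fixed by $x_{\ep_1}(\OF)$ and $x_{-\ep_1}(\p^{c-1})$. By \eqref{sl2eq} it is fixed by $\ep_1^\vee(u)$ for all $u\in1+\p^{c-1}$. But this element acts on $v$ by $\omega(u)^{-1}$, so $v=0$.

Assume that $c=1$. Then $v'\in V_{-1}$ is fixed by $\bar N(\OF)$. Lemma \ref{coverlemma} gives $\pr_0v'=v$ and $\pr_{\bar Z(\OF)}v=q^{-\dim Z}v'$. Therefore
$$
\pr_K\pr_{\bar N(\OF)}v=q^{-\dim Z}\pr_Kv'=q^{-\dim Z}v.
$$
On the other hand, $K$ is the inverse image of $P(\OF/\p)$ in $G(\OF)$. No Weyl group element outside $S_n$ fixes the character $\omega\circ d$ of $T(\OF)$. By the Bruhat decomposition, $\pr_K\pi(g)\pr_K=0$ for $g\in G(\OF)\setminus K$. So the left side also equals $q^{-\dim N}v$, and again $v=0$.
\end{proof}

We next compare $R(V)$ with a representation of $\GL(n+1,F)$. For $0\le k\le n$ fix an irreducible supercuspidal representation $\sigma$ of $\GL(n-k+1,F)$, which we take to be a ramified character if $k=n$. Let $Q'$ be the lower triangular parabolic subgroup of $\GL(n+1,F)$ of type $(k,n-k+1)$. The group $S=Q'\cap\PP$ maps onto $\GL(k,F)\times\PP_{n-k+1}$. For a fixed representation $\tau$ of $\GL(k,F)$, define an exact functor on representations $E$ of $\PP_{n-k+1}$ by
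$$
\FF(E)=\ind_S^\PP\big(|\det|^{-(n+1-k)/2}\tau\otimes|\det|^{k/2}E\big).
$$

\begin{lemma}
\label{comparelemma}
Let $\tau$ have unramified support and let $\pi'$ be purely ramified. Put
$$
V=\Ind_{Q_k}^G(\tau\otimes\pi'),\qquad \Pi=\Ind_{Q'}^{\GL(n+1,F)}(\tau\otimes\sigma).
$$
If $\pi'$ is not generic, then $A(V)=0$. If $\pi'$ is generic, then $\FF(\mathcal E_0(\C))$ embeds $\PP$-equivariantly in both $R(V)$ and $\Pi$, and in each case its image contains all $K_n$-fixed vectors.
\end{lemma}
\begin{proof}
We begin with two vanishing statements.

(a) If $E^{K_{n-k}}=0$, then $\FF(E)^{K_n}=0$. Indeed, $S\backslash\PP/K_n$ has representatives in the subgroup $Fe_1+\dots+Fe_k$ of $F^n$, and these commute with $K_{n-k}$.

(b) For $1\le i\le n$ let $\PP^{(i)}$ be the stabilizer in $\PP$ of $Fe_1+\dots+Fe_i$. Let $Y_i$ be its normal subgroup of matrices $\left[\begin{smallmatrix}g&*\\&1\end{smallmatrix}\right]$ with $g\in\GL(i,F)$. Suppose that $Y_i\subset S'\subset\PP^{(i)}$, and that $\xi$ is a representation of $S'$ on which $Y_i$ acts through $\GL(i,F)$ with no $K_i$-fixed vectors. Then $\ind_{S'}^\PP\xi$ has no $K_n$-fixed vectors. Indeed, $\PP=\PP^{(i)}K_n$, and the value of a $K_n$-fixed function at a point of $\PP^{(i)}$ is fixed by a conjugate of $K_i$.

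The double cosets $Q_k\backslash G/P$ are represented by the Weyl group elements $w_i$, $0\le i\le k$, that change the signs of $\ep_1,\dots,\ep_i$. They give a filtration of $R(V)$, as in section 5 of \cite{BZ}. Its $i$th piece is compactly induced from the image $S_i$ in $\PP$ of $P\cap w_i^{-1}Q_kw_i$. Up to a positive character, the inducing representation is the space of coinvariants of $(\tau\otimes\pi')^{w_i}$ under $Z\cap w_i^{-1}Q_kw_i$.

Let $i\ge1$ and $e\le i<f$. The element $w_i$ sends $\ep_e$ and $\ep_e-\ep_f$ to roots of $\bar N_k$, and sends $\ep_f-\ep_e$ to a root of $N_k$. Hence $Y_i\subset S_i\subset\PP^{(i)}$, and $Y_i$ acts through $\GL(i,F)$. Also $w_i$ sends $\ep_e+\ep_f$ to $\ep_f-\ep_e$, so the coinvariants factor through a Jacquet module of $\tau$ of type $(i,k-i)$. Because of the conjugation by $w_i$, the supercuspidal support of the action of $\GL(i,F)$ consists of unramified multiples of $\omega$. By (b), this piece has no $K_n$-fixed vectors.

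The piece with $i=0$ is the subrepresentation coming from the functions $f$ supported on the open set $Q_kP$. Here $S_0=S$, and $p(f)$ is the function
\begin{equation}
\label{openeq}
g\longmapsto|\det g|^{-(n-1)/2}\int_{Z\cap N_k}(1\otimes p)f(zg)\,dz
\end{equation}
on $\PP$. On $(g_1,g_2)\in\GL(k,F)\times\GL(n-k,F)$ we have $\delta_{Q_k}^{1/2}=|\det g_1|^{-(2n-k)/2}$, and the modulus of $Z\cap N_k$ is $|\det g_1|^{n-1}|\det g_2|^k$. Adding the exponents shows that this piece is $\FF(R(\pi'))$.

For $j\ge1$, the representation $\rho_j$ in the filtration of $R(\pi')$ is an unramified twist of a quotient of the Jacquet module of $\pi'$ with Levi factor $\GL(j,F)\times G_{n-k-j}$. It has no $K_j$-fixed vectors, since $\pi'$ is purely ramified. By (a) and Lemma \ref{derivlemma}, $A(V)=\FF(\mathcal E_0(\rho_0))^{K_n}$. Here $\rho_0=\C$ if $\pi'$ is generic, and $\rho_0=0$ otherwise.

Finally, the functions in $\Pi$ supported on $Q'\PP$ form the subrepresentation $\FF(\sigma)=\FF(\mathcal E_0(\C))$. If $k\ge1$ there is one further double coset. It gives a quotient induced from $\PP^{(n-k+1)}$, with $\GL(n-k+1,F)$ acting by an unramified twist of $\sigma$. By (b) this quotient has no $K_n$-fixed vectors.
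\end{proof}

We call $V=\tau\rtimes\pi'$ \emph{standard} if $\pi'$ is generic and purely ramified, and $\tau=\delta_1\times\dots\times\delta_t$ is a standard module with unramified support. We write $t=t(\tau)$. Each $\delta_i$ is an unramified twist of a Steinberg representation. So $L(s,\tau)$ has degree $t(\tau)$, and $a(\tau)=k-t(\tau)$. By Rodier's theorem, a standard $V$ has a one-dimensional space of Whittaker functionals, and these factor through $R(V)$.

\begin{lemma}
\label{freelemma}
Let $V=\tau\rtimes\pi'$ be standard, with $L(s,\tau)=\prod_i(1-\alpha_iq^{-s})^{-1}$. Then $A(V)$ is a free $\HH$-module on a generator $w_V$ satisfying \eqref{essentialeq}, and $R(V)^{\PP(\OF)}=\HH^+w_V$. There is an integer $\kappa(V)\ge c$ such that
$$
A_l(V)=\HH^+(l-\kappa(V))\,w_V\qquad\text{for all }l\in\Z.
$$
\end{lemma}
\begin{proof}
The representation $\Pi$ of Lemma \ref{comparelemma} is a standard module, because $\sigma$ commutes with each $\delta_i$. Moreover $L(s,\Pi)=L(s,\tau)$. The Whittaker functional of $\Pi$ is non-zero on $\FF(\mathcal E_0(\C))$. By exactness of Whittaker coinvariants, so is that of $V$, and the two restrictions are proportional. The first assertion now follows from Theorem \ref{gltheorem}.

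By Lemma \ref{rochelemma}, $V^\iota\cong\tau^\iota\rtimes\pi'^\iota$ is standard for the central character $\omega^{-1}$. We have $R(V^\iota)=\bar R(V)^\iota$, and $\iota$ acts on $\HH$ by inverting the $X_j$. So $\bar A(V)$ is free on a generator $\bar w_V$, and its vectors fixed by all $x_{-\ep_i}(\OF)$ form $\iota(\HH^+)\bar w_V$. Conjugating by $\eta^l$, the vectors fixed by all $x_{-\ep_i}(\p^l)$ form $T_n^l\iota(\HH^+)\bar w_V$.

The map $\beta$ is an isomorphism of free $\HH$-modules of rank one, and the units of $\HH$ are the non-zero multiples of the powers of $T_n$. Hence
\begin{equation}
\label{kappaeq}
\beta w_V\in\C^\times T_n^{\kappa}\bar w_V
\end{equation}
for an integer $\kappa=\kappa(V)$. Thus $hw_V\in A_l(V)$ if and only if $h\in\HH^+\cap T_n^{l-\kappa}\iota(\HH^+)=\HH^+(l-\kappa)$. Lemma \ref{lowerlemma} gives $\kappa\ge c$.
\end{proof}

Note that $\kappa(V)$ is the least $l$ for which all $x_{-\ep_i}(\p^l)$ fix $\beta w_V$. It remains to compute this integer. For the character $\omega$ of $G_0$ we set $\kappa(\omega)=c$.

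\begin{lemma}
\label{kappalemma}
If $V=\tau\rtimes\pi'$ is standard, then $\kappa(V)=\kappa(\pi')+a(\tau)$.
\end{lemma}
\begin{proof}
Assume first that $\tau$ is an unramified principal series, with spherical vector $v_\tau$. Put $l=\kappa(\pi')$, and let $K$ and $K'$ be as in Lemma \ref{intersectlemma}. Let $v$ span the line $\pr_{K'}\pi'$. By Lemma \ref{intersectlemma} there is a unique $f\in\pr_K\Ind_{Q_k}^G(\tau\otimes\pi')$ that is supported on $Q_kK$ and satisfies $f(1)=v_\tau\otimes v$. By the same lemma and \eqref{openeq}, $p(f)$ is the $\PP(\OF)$-invariant function supported on $S\PP(\OF)$ whose value at $1$ is a positive multiple of $v_\tau\otimes p(v)$.

The same construction applies to $\Pi$, using $\Gamma_1(\p^{a(\sigma)})$ and the essential vector $v_\sigma$ of $\sigma$. It yields the essential vector of $\Pi$, since $a(\Pi)=a(\sigma)$. As $Q'\Gamma_1(\p^{a(\sigma)})=Q'\PP(\OF)$, this vector is the $\PP(\OF)$-invariant function supported on $S\PP(\OF)$ with value $v_\tau\otimes v_\sigma$ at $1$. The vectors $p(v)$ and $v_\sigma$ are proportional in $\mathcal E_0(\C)$, because $\Psi$ is constant on both. Hence $p(f)$ is a non-zero multiple of $w_V$. In particular $\kappa(V)\le l$.

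If $k=n$, then $l=c$ and we have equality. If $k<n$, evaluation at $1$ induces a map $\bar R(V)\to\tau\otimes\bar R(\pi')$, because $\bar N\subset Q_k$. This map commutes with $x_{-\ep_i}(F)$ for $i>k$, and it sends $\bar p(f)$ to $v_\tau\otimes\bar p(v)$. So $\bar p(v)$ is fixed by the groups $x_{-\ep_i}(\p^{\kappa(V)})$, and $\kappa(V)\ge l$.

For general $\tau$ it now suffices to show that $\kappa(\tau\rtimes\pi')+t(\tau)$ depends only on $\pi'$ and the supercuspidal support of $\tau$. Let $\tau_1$ be the irreducible generic representation with this support. Then $V_1=\tau_1\rtimes\pi'$ is a standard subrepresentation of $V$. By \eqref{essentialeq}, $w_{V_1}$ is proportional to $\prod_jh(X_j)\,w_V$, where $h$ is a rational function with $h(0)=1$ and of degree $t(\tau)-t(\tau_1)$. Since $w_{V_1}\in\HH^+w_V$, the function $h$ is a polynomial. In the same way, $\bar w_{V_1}$ is proportional to $\prod_j\bar h(X_j^{-1})\,\bar w_V$ for a polynomial $\bar h$ with $\bar h(0)=1$. The map $\beta$ is natural in $V$, so \eqref{kappaeq} gives
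$$
T_n^{\kappa(V_1)}\prod_j\bar h(X_j^{-1})\in\C^\times\,T_n^{\kappa(V)}\prod_jh(X_j).
$$
Comparing the highest powers of $X_1$, we obtain $\kappa(V_1)=\kappa(V)+t(\tau)-t(\tau_1)$.
\end{proof}

\begin{lemma}
\label{gammalemma}
Let $\pi'$ be a generic, purely ramified representation of $G_n$, and put $m=\kappa(\pi')+(n-1)c$. Then $\gamma(s,\pi',\psi)\in\C^\times q^{-ms}$.
\end{lemma}
\begin{proof}
For $n=0$ we have $m=0$ and $\gamma=1$, so let $n\ge1$. We work in $G_{n+1}$, with $l=\kappa(\pi')$ and $K=K(l,l)$. Let $v$ span $\pr_{K'}\pi'$. Put
$$
I(s)=\Ind_{Q_1}^{G_{n+1}}(|\cdot|^s\otimes\pi'),\qquad I'(s)=\Ind_{P_1}^{G_{n+1}}(|\cdot|^s\otimes\pi').
$$
By Lemmas \ref{rochelemma}, \ref{keylemma}, \ref{freelemma} and \ref{kappalemma}, the spaces $\pr_KI(s)$ and $\pr_KI'(s)$ are one-dimensional. They are spanned by the functions $f$ and $f'$ that are supported on $Q_1K$ and $P_1K$ and take the value $v$ at $1$. Let $\mathcal M(s):I(s)\to I'(s)$ and $\mathcal M'(s):I'(s)\to I(s)$ be the intertwining operators given by integration over $N_1$ and $\bar N_1$, with the product measures in the root coordinates. We claim that
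\begin{equation}
\label{voleq}
\mathcal M(s)f=\vl(K\cap N_1)f',\qquad \mathcal M'(s)f'=\vl(K\cap\bar N_1)f.
\end{equation}

Let $\ell$ be a non-zero Whittaker functional of $\pi'$. Write $\det$ for the character of $P$ given by the determinant of the general linear factor of $M$. Since $\Psi(p(v))$ is a non-zero constant, $\ell(v)\ne0$, and $\ell(\pi'(g)v)=0$ for all $g\in P\cap G_n$ with $|\det g|\ne1$. We know that $\mathcal M(s)f$ is a multiple of $f'$. So for the first identity it is enough to show that $\ell(f(u))=0$ for $u\in N_1\setminus K$.

Suppose that $u\in N_1$ and $\ell(f(u))\ne0$. Write $u=yk$ with $y\in Q_1\cap P$ and $k\in K\cap P$, and let $(t,g)\in F^\times\times(P\cap G_n)$ be the Levi component of $y$. Then $|\det g|=1$ and $|t\det g|=|\det y|=1$, so $t$ is a unit. Write $u=u_1u_2$ with $u_1\in N\cap N_1$ and $u_2\in\GL(n+1,F)\cap N_1$. The first row of $u_2$ is $t$ times a row of an element of $K_{n+1}$. Hence $u_2\in K$. Then $u_1\in Q_1K$, and $u_1\in K$ by Lemma \ref{intersectlemma}. This proves the first identity where the integral converges, and so everywhere.

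For the second identity, use a Whittaker functional of $\pi'^\iota$ composed with $\pi'(\eta)^{-l}$, where $\eta\in G_n$. By \eqref{kappaeq} it has the same two properties as $\ell$, with $\bar P$ in place of $P$. The transposed argument then applies.

The group $N_1$ contains the root $\ep_1$ and $n$ roots $\ep_1+\ep_j$. Its remaining roots lie in $M$. So \eqref{voleq} gives
$$
\mathcal M'(s)\mathcal M(s)=q^{nl}\cdot q^{-l-n(l+c)}=q^{-l-nc}.
$$
On the other hand, the inverse of this composition is a product of two local coefficients. By Theorem 3.5 and Corollary 3.6 of \cite{Sh}, it equals
$$
\gamma(s,\pi'^\vee,\psi)\,\gamma(-s,\pi',\psi^{-1})\,\gamma(2s,\omega^{-1},\psi)\,\gamma(-2s,\omega,\psi^{-1})
$$
up to a constant of absolute value one. The product of the last two factors is $q^c$. We also have $\gamma(s,\pi'^\vee,\psi)\gamma(1-s,\pi',\psi^{-1})=1$. Writing $\gamma(s,\pi',\psi^{-1})=\phi(q^{-s})$ with $\phi$ a rational function, we conclude that $\phi(qY)=\zeta q^m\phi(Y)$ with $|\zeta|=1$. Such a function has no zeros or poles in $\C^\times$. It is therefore a monomial, necessarily of degree $m$. The same argument applies with $\psi^{-1}$ in place of $\psi$.
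\end{proof}

\begin{lemma}
\label{factorlemma}
Let $\pi=\tau\rtimes\pi'$ be irreducible, as in Lemma \ref{rochelemma}. If $\pi$ is tempered, then so is $\tau$. If $\pi'$ is generic, then the tempered datum of $\pi$ is generic, and
$$
L(s,\pi)=L(s,\tau),\qquad a(\pi)=\kappa(\pi')+a(\tau)+(n-1)c.
$$
\end{lemma}
\begin{proof}
After an unramified twist we may assume that $\omega$ is unitary. Let $\tau$ be the Langlands quotient of $\tau_+\times\tau_0\times\tau_-$, where the three standard modules have positive, zero and negative exponents. Let $\pi'$ be the Langlands quotient of $\xi\rtimes\pi_0$ with $\pi_0$ tempered. Lemma \ref{rochelemma} and conjugation by a Weyl group element give $\tau_-\rtimes\pi'\cong\omega\tau_-^\iota\rtimes\pi'$. So $\pi$ is a quotient of $\tau_+\times\tau_0\times\omega\tau_-^\iota\times\xi\rtimes\pi_0$. Representations of general linear groups with inertially disjoint supports commute. Hence the Langlands data of $\pi$ consist of the factors of $\tau_+$, $\omega\tau_-^\iota$ and $\xi$, together with the irreducible tempered representation $\tau_0\rtimes\pi_0$. This gives the first assertion.

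If $\pi'$ is generic, so are $\pi_0$ and $\tau_0\rtimes\pi_0$. By multiplicativity \cite{Sh}, the $\gamma$-factor of $\tau_0\rtimes\pi_0$ is the product of those of $\tau_0$, $\omega\tau_0^\vee$ and $\pi_0$. The last two are monomials, by the ramification of $\omega$ and by Lemma \ref{gammalemma}. The $L$-factors of $\xi$, $\omega\xi^\vee$ and $\omega\tau^\vee$, and of their contragredients, are all $1$. Therefore $L(s,\pi)=L(s,\tau)$ and
$$
\varepsilon(s,\pi,\psi)=\varepsilon(s,\tau,\psi)\,\varepsilon(s,\omega\tau^\vee,\psi)\,\gamma(s,\pi',\psi).
$$
By Lemma \ref{gammalemma}, $a(\pi)=a(\tau)+kc+\kappa(\pi')+(n-k-1)c$.
\end{proof}

\begin{theorem}
\label{finaltheorem}
Let $(\pi,V)$ be an irreducible, admissible representation of $\GSpin(2n+1,F)$ with ramified central character. Then assertions i)--v) of the Main Theorem hold.
\end{theorem}
\begin{proof}
Write $\pi=\tau\rtimes\pi'$. If $\pi'$ is not generic, then all $V(m)$ vanish by Lemmas \ref{keylemma} and \ref{comparelemma}. Assume that $\pi'$ is generic. Let $\tilde\tau$ be the standard module with quotient $\tau$, and put $\tilde V=\tilde\tau\rtimes\pi'$ and $a=a(\pi)$. Lemmas \ref{freelemma}, \ref{kappalemma} and \ref{factorlemma} give
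$$
a=\kappa(\tilde V)+(n-1)c\ge nc.
$$
The surjection $\tilde V\to V$ maps $\tilde V(m)$ onto $V(m)$ and $A(\tilde V)$ onto $A(V)$. Let $w$ be the image of $w_{\tilde V}$. By Lemmas \ref{keylemma} and \ref{freelemma},
\begin{equation}
\label{finaleq}
A(V)=\HH w,\qquad V(m)\cong p(V(m))=\HH^+(m-a)\,w.
\end{equation}

By Lemma \ref{comparelemma}, $A(V)\cong\Pi^{K_n}$ with $\Pi\cong\sigma\times\tau$. This representation is irreducible, and its highest derivative is $\tau^-$. So Lemma \ref{derivlemma} shows that $w\ne0$ exactly when $\tau^-$ is unramified. The representation $\pi$ is generic if and only if $\tau$ and $\pi'$ are generic, and then $j=0$. If $\pi$ is tempered, then $\tau$ is tempered and hence generic. This proves i), and ii) follows from \eqref{finaleq}.

Assume from now on that $w\neq0$. Its annihilator is the kernel of the map $\varphi:\HH_n\to\HH_r$ of Lemma \ref{derivlemma}. Each $\varphi(T_i)$ is a linear combination of the elements $T_0,\dots,T_r$ of $\HH_r$. For $i\le r$ these combinations are triangular with non-zero diagonal. So the monomials of degree at most $m-a$ in $T_1,\dots,T_r$, applied to $w$, are a basis of $\HH^+(m-a)w$. By \eqref{thetaeq} this is iii).

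Let $W$ be the Whittaker function of the vector in $\tilde V(a)$ that maps to $w_{\tilde V}$. Expand \eqref{essentialeq} by Cauchy's identity, and take into account the twist in the definition of $R(\tilde V)$. For $\nu_1\ge\dots\ge\nu_n\ge0$ we obtain
$$
W(\varpi^\nu)=|\det\varpi^\nu|^{n/2}\delta_n^{1/2}(\varpi^\nu)s_\nu(\alpha)=\delta_B^{1/2}(\varpi^\nu)s_\nu(\alpha),
$$
and $W(\varpi^\nu)=0$ for all other $\nu$. Here $\alpha=(\alpha_1,\dots,\alpha_n)$ is given by $L(s,\pi)=L(s,\tau)$. If $\pi$ is generic, then $\tilde V=V$, and this is v).

Since $\tilde V(a)$ is a line, we may compute $\lambda_i$ in $\tilde V$. With $K=\K{a}$ we get $\lambda_i=\sum W(g)$, the sum being over $g\in K\mu_iK/K$. As $\mu_i^{-1}(K\cap\bar N)\mu_i\subset K$, these cosets have representatives in $(K\cap N)K_n\mu_i$. Each coset in $K_n\mu_iK_n/K_n$ lies under $[K\cap N:\mu_i(K\cap N)\mu_i^{-1}]=q^{ni}$ of them, and $\psi_U$ is trivial on $K\cap U$. The cosets in $K_n\mu_iK_n/K_n$ have representatives $u\varpi^\nu$, with $u$ integral, unipotent and upper triangular, and with $\varpi^\nu$ a permutation of $\mu_i$. Only the $q^{i(n-i)}$ cosets with $\varpi^\nu=\mu_i$ contribute. Therefore
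$$
\lambda_i=q^{i(2n-i)}W(\mu_i)=q^{i(2n-i)/2}\sum_{j_1<\dots<j_i}\alpha_{j_1}\cdots\alpha_{j_i},
$$
which is iv).
\end{proof}

\section{Twist in rank $n$}
\label{twistsec}
Let $(\pi,V)$ be a generic, irreducible, admissible representation of $G$ with arbitrary central character $\omega_\pi$, and write $W_v$ for the Whittaker function of $v\in V$. Let $\chi$ be a character of $F^\times$ such that $\omega=\chi^2\omega_\pi$ is ramified. For a representation of $\SO(2n+1,F)$, this allows every $\chi$ whose restriction to $\OF^\times$ has order greater than two. The representation $\chi\otimes\pi=(\chi\circ\simi)\pi$ acts on $V$ and has central character $\omega$. Let $K=\K{a(\chi\otimes\pi)}$ be formed with $c=c(\omega)$, and give it volume one. Fix a Haar measure on $U$. For $v\in V$ and a compact open subgroup $U_0$ of $U$, define
$$
T_\chi(v)=\int_K\int_{U_0}\chi(\simi(k))\,\omega(d(k))^{-1}\,\psi_U(u)^{-1}\,\pi(ku)v\,du\,dk.
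$$
On paramodular vectors in a generic representation, the quadratic twisting operator of \cite{JR} has one-dimensional image and depends only on $W_v(1)$. The next theorem gives the same two properties here, with the newform as the image.

\begin{theorem}
For each $v\in V$, the vector $T_\chi(v)$ is independent of $U_0$ once $U_0$ is sufficiently large. There is a constant $C\ne0$ such that
$$
T_\chi(v)=C\,W_v(1)\,v_{\chi\otimes\pi}\qquad\text{for all }v\in V.
$$
\end{theorem}
\begin{proof}
The integral over $K$ is the projection $\pr_K$ for $\chi\otimes\pi$. By the Main Theorem it has rank one. So it has the form $v\mapsto\langle v,v^\vee\rangle v_{\chi\otimes\pi}$, where $v^\vee$ spans the eigenspace of $\omega^{-1}\circ d$ in $(\chi\otimes\pi)^\vee$. This eigenspace is one-dimensional, so by iii) of the Main Theorem $v^\vee$ is the newform of the generic representation $(\chi\otimes\pi)^\vee$. By v), applied with $\psi^{-1}$, its Whittaker function $W^\vee$ satisfies $W^\vee(1)\ne0$. By Proposition 2.3 of \cite{LM}, the integral
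$$
\int_{U_0}\psi_U(u)^{-1}\langle\pi(u)v,v^\vee\rangle\,du
$$
stabilizes as $U_0$ grows, and the stable value defines a non-degenerate pairing between the one-dimensional spaces of Whittaker coinvariants. It is therefore a fixed non-zero multiple of $W_v(1)W^\vee(1)$.
\end{proof}

\begin{thebibliography}{JPSS}
\bibitem[AS]{AS} M. Asgari and F. Shahidi, \emph{Generic transfer for general spin groups}, Duke Math. J. \textbf{132} (2006), 137--190.
\bibitem[AL]{AL} A. O. L. Atkin and W. Li, \emph{Twists of newforms and pseudo-eigenvalues of $W$-operators}, Invent. Math. \textbf{48} (1978), 221--243.
\bibitem[AKY]{AKY} H. Atobe, S. Kondo and S. Yasuda, \emph{Local newforms for the general linear groups over a non-archimedean local field}, Forum Math. Pi \textbf{10} (2022), e24.
\bibitem[BD]{BD} J. Bernstein (written by P. Deligne), \emph{Le ``centre'' de Bernstein}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984, 1--32.
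\bibitem[BZ]{BZ} I. N. Bernstein and A. V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'Ecole Norm. Sup. \textbf{10} (1977), 441--472.
\bibitem[BHK]{BHK} C. Bushnell, G. Henniart and P. Kutzko, \emph{Local Rankin--Selberg convolutions for $\GL_n$: explicit conductor formula}, J. Amer. Math. Soc. \textbf{11} (1998), 703--730.
\bibitem[BK]{BK} C. Bushnell and P. Kutzko, \emph{Smooth representations of reductive $p$-adic groups: structure theory via types}, Proc. London Math. Soc. \textbf{77} (1998), 582--634.
\bibitem[Ca]{Ca} W. Casselman, \emph{On some results of Atkin and Lehner}, Math. Ann. \textbf{201} (1973), 301--314.
\bibitem[Ch1]{Ch1} Y. Cheng, \emph{Local newforms for generic representations of $p$-adic $\SO_{2n+1}$: Uniqueness}, arXiv:2510.03068.
\bibitem[Ch2]{Ch2} Y. Cheng, \emph{Local newforms for generic representations of $p$-adic $\SO_{2n+1}$: Reduction}, arXiv:2605.15678.
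\bibitem[G]{G} B. Gross, \emph{On the Langlands correspondence for symplectic motives}, Izv. Math. \textbf{80} (2016), 678--692.
\bibitem[J]{J} H. Jacquet, \emph{A correction to ``Conducteur des repr\'esentations du groupe lin\'eaire''}, Pacific J. Math. \textbf{260} (2012), 515--525.
\bibitem[JPSS]{JPSS} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. \textbf{256} (1981), 199--214.
\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{The Whittaker models of induced representations}, Pacific J. Math. \textbf{109} (1983), 107--120.
\bibitem[JR]{JR} J. Johnson-Leung and B. Roberts, \emph{Twisting of paramodular vectors}, Int. J. Number Theory \textbf{10} (2014), 1043--1065.
\bibitem[LM]{LM} E. Lapid and Z. Mao, \emph{A conjecture on Whittaker--Fourier coefficients of cusp forms}, J. Number Theory \textbf{146} (2015), 448--505.
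\bibitem[LZ]{LZ} D. Loeffler and S. Zerbes, \emph{Iwasawa theory for quadratic Hilbert modular forms}, arXiv:2006.14491.
\bibitem[Ma]{Ma} N. Matringe, \emph{Essential Whittaker functions for $GL(n)$}, Doc. Math. \textbf{18} (2013), 1191--1214.
\bibitem[O]{O} T. Okazaki, \emph{Local Whittaker-newforms for $GSp(4)$ matching to Langlands parameters}, arXiv:1902.07801.
\bibitem[Re]{Re} M. Reeder, \emph{Old forms on $\GL_n$}, Amer. J. Math. \textbf{113} (1991), 911--930.
\bibitem[Ren]{Ren} D. Renard, \emph{Repr\'esentations des groupes r\'eductifs $p$-adiques}, Cours Sp\'ecialis\'es \textbf{17}, Soc. Math. France, 2010.
\bibitem[RS]{RS} B. Roberts and R. Schmidt, \emph{Local Newforms for $\GSp(4)$}, Lecture Notes in Math. \textbf{1918}, Springer, 2007.
\bibitem[Ro1]{Ro1} A. Roche, \emph{Types and Hecke algebras for principal series representations of split reductive $p$-adic groups}, Ann. Sci. \'Ecole Norm. Sup. \textbf{31} (1998), 361--413.
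\bibitem[Ro2]{Ro2} A. Roche, \emph{Parabolic induction and the Bernstein decomposition}, Compositio Math. \textbf{134} (2002), 113--133.
\bibitem[Sh]{Sh} F. Shahidi, \emph{A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. \textbf{132} (1990), 273--330.
\bibitem[Shi]{Shi} T. Shintani, \emph{On an explicit formula for class-1 ``Whittaker functions'' on $GL_n$ over $P$-adic fields}, Proc. Japan Acad. \textbf{52} (1976), 180--182.
\bibitem[T]{T} P.-Y. Tsai, \emph{On newforms for split special odd orthogonal groups}, Ph.D. thesis, Harvard University, 2013.
\bibitem[Z]{Z} A. V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ecole Norm. Sup. \textbf{13} (1980), 165--210.
\end{thebibliography}

\end{document}
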